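\documentclass{amsart}
\usepackage{amssymb,amsmath,mathtools,mathrsfs,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Hs}{\mathbb{H}}
\newcommand{\Ls}{\mathbb{L}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\Ws}{\mathbb{W}}
\newcommand{\g}{\gamma}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\av}{\mathrm{av}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
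\allowdisplaybreaks

\begin{document}

\title[Transport noise and arbitrary fractional dissipation]{A single transport noise prevents blow-up\\ of 3D Navier-Stokes equations\\ with any fractional dissipation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the 3D Navier-Stokes equations with dissipation $(-\Delta)^\g$, the energy is supercritical whenever $\g<\frac54$. Agresti proved that a suitable transport noise yields global smooth solutions with high probability, first for $\g>1$ and then for $\g=1$.

We prove this in the whole range $0<\g<\frac54$, and for data in the critical Sobolev space. The noise consists of one Brownian motion and one fixed vector field, and the probability of blow-up is exponentially small in its intensity. The same noise delays blow-up of the 3D Euler equations beyond any given time. With a suitable adapted intensity, solutions of both equations are global almost surely. The proof uses a dispersive effect of the stochastic pressure in place of enhanced dissipation.
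\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
We study the following fractional Navier-Stokes equations (NSEs) with transport noise on $\T^3=(\R/2\pi\Z)^3$:
\begin{equation}\label{eq:NS}
\left\{
\begin{aligned}
\partial_t u+(u\cdot\nabla)u+\nu(-\Delta)^\g u&=-\nabla p+\sqrt{\mu}\,\big[-\nabla\widetilde p+(\sigma\cdot\nabla)u\big]\circ\dot W,\\
\nabla\cdot u&=0,\\
u(0,\cdot)&=u_0.
\end{aligned}
\right.
\end{equation}
The unknowns are the velocity $u$ and the two pressures $p,\widetilde p$. The vector field $\sigma$ is smooth and divergence-free, $W$ is a real Brownian motion, $\mu>0$ is the intensity of the noise, and $\circ$ stands for Stratonovich integration. The operator $(-\Delta)^\g$ has symbol $|\xi|^{2\g}$, and $\nu\ge0$. Thus $\g=1$ gives the usual NSEs, and $\nu=0$ gives the Euler equations.

Without noise, smooth solutions are global if $\nu>0$ and $\g\ge\frac54$, by a theorem of J.-L.\ Lions \cite{Lions}. For general large data this has been extended only to a neighbourhood of that threshold \cite{Tao,CDLM,CH}. At the other end of the range, singularities are known for small $\g$ in the presence of a force \cite{CMZ}, and the recent preprint \cite{ABC} reports blow-up from smooth data for the Euler equations on $\T^3$.

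Agresti \cite{A24} showed that, for each $\g>1$ and each ball of subcritical data, there is a transport noise for which solutions are global with high probability. In \cite{A26} he reached the case $\g=1$. We remove the lower bound on $\g$ altogether. The following summarizes Theorems \ref{t:main} and \ref{t:euler}.

\begin{theorem}[Global smooth solutions for any dissipation -- Informal statement]\label{t:intro}
There is a divergence-free trigonometric polynomial $\sigma$ with the following property. Let $\nu>0$,
$$0<\g<\tfrac54,$$
and let $\mathcal K$ be a compact set of divergence-free fields in the critical space $H^{5/2-2\g}$. Then there are $c,C>0$ such that, with probability at least $1-Ce^{-c\mu}$, all solutions of \eqref{eq:NS} with $u_0\in\mathcal K$ are global and smooth for $t>0$.

If $\nu=0$, a bound of the same form holds for existence up to any prescribed time, for bounded sets of data in $H^\delta$ with $\delta>\frac52$.
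\end{theorem}

Balls of $H^\delta$ with $\delta>\frac52-2\g$ are relatively compact in the critical space, and so are the Besov balls of \cite[Theorem 2.2]{A24}. Apart from the range of $\g$, Theorem \ref{t:intro} adds three things to \cite{A24,A26}. Large critical data are allowed. One event works for all data in $\mathcal K$. Finally, $\sigma$ does not depend on $\g$, $\nu$, the data or the required probability. By letting the intensity vary in time we also obtain probability one, and global solutions of the Euler equations; see Corollary \ref{c:as}.

\subsection{Earlier work on regularization by transport noise}
Transport noise on the velocity describes advection by unresolved fast motions \cite{MR}, and it leaves the energy balance unchanged. Its regularizing effect on linear transport equations was discovered by Flandoli, Gubinelli and Priola \cite{FGP}. Galeati \cite{Gal} found that a noise spread over many high Fourier modes acts in the limit as an additional viscosity. Flandoli and Luo \cite{FL} used this scaling limit to suppress blow-up when the noise transports the vorticity; see \cite{FHLN} for a deterministic counterpart.

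The works \cite{A24,A26}, which are the closest to ours, carry the scaling limit over to the velocity equation. The first uses stochastic maximal regularity, and the second a large-scale regularity theory. Agresti, Butori and Luongo \cite{ABL} treat Lie-transport noise with logarithmic hyperviscosity. These arguments rest on parabolic estimates in which the dissipation has at least the order of the It\^o correction, and this fails for $\g<1$.

For the Euler equations, Jiao and Romito \cite{JR} obtain delayed blow-up by a pseudo-transport noise. It contains powers of $-\Delta$, chosen so that a Sobolev norm of order larger than $\frac52$ is conserved, and this excludes transport noise itself. Blow-up can also be prevented by noises that do not conserve energy \cite{GV,BMX,Bag}. We know of no earlier result of the type of Theorem \ref{t:intro} for transport noise on the velocity when $\g<1$ or $\nu=0$.

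\subsection{Strategy -- Dispersion in place of mixing}
A noise that enhances dissipation does so by creating small scales, which is harmful when the dissipation is weak. We choose a noise that does not mix:
$$\sigma(x)=(aV(x_3),1),\qquad V:\T\to\R^2,\quad a\in\R.$$
Let $\p$ be the Helmholtz projection and $L=\p(\sigma\cdot\nabla)$. The proof has three ingredients.
\begin{itemize}
\item The operators $\partial_1,\partial_2,L$ commute, and $1-\partial_1^2-\partial_2^2-L^2$ is elliptic. Hence the noise conserves an equivalent norm on \emph{every} Sobolev space, and the local theory is uniform in $\mu$.
\item The flow of $\sigma$ is periodic, so $\sigma\cdot\nabla$ has spectrum $\ii\Z$. The projection $\p$, that is, the stochastic pressure, moves one family of eigenvalues away from $\ii\Z$. We show that for suitable $V$ and $a$ these eigenvalues have only trivial resonances.
\item As $\mu\to\infty$, the non-resonant interactions average out. What remains is a linear equation together with a stack of two-dimensional flows, and this system obeys global bounds for all $\g$ and $\nu$.
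\end{itemize}

The scheme of filtering a fast group and studying the resonant limit is due to Schochet \cite{Sch}. It was applied to rotating fluids, with generic non-resonance conditions, by Babin, Mahalov and Nicolaenko \cite{BMN} and Gallagher \cite{Gallagher}; see \cite{FM} for a version with additive noise. Layerwise two-dimensional limits are familiar from strongly stratified fluids \cite{EM}. Averaging by a Brownian modulation of the dispersion was exploited for Schr\"odinger equations in \cite{DT,CG}. Our contribution is to show that a transport noise can play the role of the fast group, which is the content of the first two items.

\subsection{Limits of the result}
The noise of \cite{A24,A26} is statistically homogeneous, has radially symmetric coefficients and lives at high frequencies. Ours is a large-scale field with a preferred direction and non-zero mean. We prove nothing about their noise for $\g<1$, nor about Lie-transport noise. For $\g=1$, the result of \cite{A26} also covers some $L^q$-based data outside $H^{1/2}$, which we do not treat.

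At constant intensity we obtain neither probability one nor global solutions of the Euler equations. Proposition \ref{p:sharp} shows that our uniform bounds fail with probability at least of order $e^{-C\mu}$, unless the deterministic solution is itself regular.

\subsection{Overview}
\begin{itemize}
\item Section \ref{s:statement}: The noise and the main results.
\item Section \ref{s:linear}: Conserved norms and non-resonance for the operator $L$.
\item Section \ref{s:local}: Local theory and small data, uniformly in the driving path.
\item Section \ref{s:limit}: Global bounds for the averaged system.
\item Section \ref{s:proof}: Averaging and proofs of the main results.
\end{itemize}

\subsection{Notation}
The torus carries the normalized Lebesgue measure, and $\overline f$ is the mean of $f$. The unit torus of \cite{A24} reduces to ours by a rescaling that changes $\nu$ and $\mu$. We write $x=(x_h,x_3)$, $f=(f_h,f_3)$, $\nabla_h=(\partial_1,\partial_2)$, $\xi=(k,n)\in\Z^2\times\Z$ and $\la\xi\ra=(1+|\xi|^2)^{1/2}$.

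We set $\Hs^s=\p H^s(\T^3;\R^3)$ and $\Ls^2=\Hs^0$; these spaces contain the constants. They are complexified in spectral arguments, and the $L^2$-product $\la\cdot,\cdot\ra$ is linear in its first entry. The bilinear map $B$ is $B(f,g)=\p[(f\cdot\nabla)g]$. The Brownian motion $W$ is defined on a filtered space $(\Omega,\mathscr A,(\mathscr F_t)_{t\geq0},\P)$ satisfying the usual conditions. Constants may depend on $\sigma,\nu,\g$ and on Sobolev exponents, but never on $\mu$ or on the driving path.

\section{Statement of the main results}\label{s:statement}

\subsection{Choice of the noise}
Fix $b_1,\dots,b_{20}\in\R^2$ whose forty coordinates are algebraically independent over $\mathbb Q$. By the Lindemann-Weierstrass theorem, one may take the numbers $e^{\sqrt q}$ with $q$ running over the first forty primes. Put
\begin{equation}\label{eq:sigma}
V(z)=2\sum_{m=1}^{20}b_m\cos(mz),\qquad \sigma(x)=(aV(x_3),1).
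\end{equation}
Theorem \ref{t:nonres} provides a countable set $E\subset\R$, depending only on $V$. Outside Section \ref{s:linear}, we fix an arbitrary $a\in\R\setminus E$.

\subsection{Solutions}
Throughout, $0<\g<\frac54$, and the regularity of the data is
$$\delta=\tfrac52-2\g\ \text{ if }\nu>0,\qquad\quad \delta>\tfrac52\ \text{ arbitrary if }\nu=0.$$
For an interval $I$, let $\mathcal E(I)=C(I;\Hs^\delta)\cap L^2_\loc(I;\Hs^{\delta+\g})$ if $\nu>0$, and $\mathcal E(I)=C(I;\Hs^\delta)$ if $\nu=0$. An \emph{intensity} is a positive progressively measurable process $\mu$ with locally bounded paths. It is a constant unless stated otherwise.

\begin{definition}[Local and maximal solutions]\label{d:sol}
Let $u_0\in\Hs^\delta$. A local solution of \eqref{eq:NS} consists of a stopping time $\tau>0$ and a progressively measurable process $u$ with paths in $\mathcal E([0,\tau))$ such that, a.s.\ for all $t<\tau$ and in the sense of distributions,
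$$u(t)=u_0+\int_0^t\Big(\frac\mu2L^2u-\nu(-\Delta)^\g u-B(u,u)\Big)\dd t'+\int_0^t\sqrt\mu\,Lu\,\dd W.$$
It is the unique maximal solution if every local solution $(u',\tau')$ satisfies $\tau'\le\tau$ and $u'=u$ on $[0,\tau')$ a.s.
\end{definition}

The unique maximal solution exists by Proposition \ref{p:ito}. It is constructed path by path, for all $u_0$ at once, and $(u,\tau)$ always denotes this version.

\subsection{Global existence by transport noise}

\begin{theorem}[Global smooth solutions -- Fractional NSEs]\label{t:main}
Let $\nu>0$, $0<\g<\frac54$, and let $\mathcal K\subset\Hs^{5/2-2\g}$ be compact. There are positive constants $c,C,(C_s)_{s\ge0}$ and events $(\Omega_\mu)_{\mu>0}$ with
\begin{equation}\label{eq:prob}
\P(\Omega_\mu)\ge1-Ce^{-c\mu}
\end{equation}
such that, on $\Omega_\mu$ and for every $u_0\in\mathcal K$,
$$\tau=\infty\qquad\text{and}\qquad\|u(t)-\overline{u_0}\|_{H^s}\le C_se^{-\nu t/2}\quad\text{for all }t\ge1,\ s\ge0.$$
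Almost every $\omega$ lies in $\Omega_\mu$ for all sufficiently large $\mu$. Moreover, a.s.,
\begin{equation}\label{eq:smooth}
u\in C^{\vartheta}_\loc((0,\tau);\Hs^s)\quad\text{for all }\vartheta<\tfrac12,\ s\ge0.
\end{equation}
\end{theorem}

\begin{theorem}[Delayed blow-up -- Euler equations]\label{t:euler}
Let $\nu=0$, $\delta>\frac52$, $T<\infty$, and let $\mathcal K\subset\Hs^\delta$ be bounded. There are positive constants $c,C,K$ and events $(\Omega_\mu)_{\mu>0}$ satisfying \eqref{eq:prob} such that, on $\Omega_\mu$ and for every $u_0\in\mathcal K$,
$$\tau>T\qquad\text{and}\qquad\sup_{t\le T}\|u(t)\|_{H^\delta}\le K.$$
Almost every $\omega$ lies in $\Omega_\mu$ for all sufficiently large $\mu$.
\end{theorem}

In the next result the intensity is built from $W$ and $\mathcal K$ alone. In particular, the noise remains linear in $u$.

\begin{corollary}[Almost sure global solutions -- Variable intensity]\label{c:as}
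Let $\nu$ and $\mathcal K$ be as in Theorem \ref{t:main} or as in Theorem \ref{t:euler}.
\begin{enumerate}[{\rm(1)}]
\item There is an adapted piecewise constant intensity for which, almost surely, $\tau=\infty$ for all $u_0\in\mathcal K$.
\item For each $\varepsilon\in(0,1)$ there is a deterministic piecewise constant intensity for which the same holds with probability larger than $1-\varepsilon$.
\end{enumerate}
\end{corollary}

These results are proved in Subsection \ref{ss:proofs}.

\section{Conserved norms and non-resonance for the noise operator}\label{s:linear}

\subsection{Sobolev norms conserved by the noise}
In this subsection $a\in\R$ is arbitrary. With $\p^\perp=\mathrm{Id}-\p$, define on all vector fields
$$L=\p(\sigma\cdot\nabla)\p,\qquad D=1-\partial_1^2-\partial_2^2-L^2-\big(\p^\perp(\sigma\cdot\nabla)\p^\perp\big)^2.$$
The four squared operators are skew-symmetric, so $D$ is symmetric and $D\ge1$. It is a classical pseudodifferential operator with principal symbol $(\xi_1^2+\xi_2^2+(\sigma\cdot\xi)^2)\mathrm{Id}$, which is elliptic because $\sigma_3=1$.

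Seeley's theorem \cite{Seeley} states that the real powers of a positive self-adjoint elliptic classical operator on a closed manifold are pseudodifferential operators of the corresponding order. Hence $D^{s/2}$ has order $s$, and
$$\la f,g\ra_s=\la D^{s/2}f,D^{s/2}g\ra,\qquad |f|_s=\|D^{s/2}f\|_{L^2}$$
define an equivalent Hilbert norm on $\Hs^s$. The map $s\mapsto|f|_s$ is non-decreasing and log-convex.

Since $\sigma$ depends only on $x_3$, the operators $D,\p,\partial_1,\partial_2,L$ commute. The eigenspaces of $D$ are finite-dimensional and consist of smooth fields. Therefore $\Ls^2$ has an orthonormal basis $\Phi$ of smooth fields $\varphi$ with
\begin{equation}\label{eq:basis}
\partial_j\varphi=\ii k_j\varphi\ \ (j=1,2),\qquad L\varphi=\ii\lambda\varphi,\qquad D\varphi=(1+|k|^2+\lambda^2)\varphi,
\end{equation}
where $k\in\Z^2$ and $\lambda\in\R$ depend on $\varphi$. We call $\lambda$ the \emph{frequency} of $\varphi$.

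The group $G_\theta=e^{\theta L}$ acts by $G_\theta\varphi=e^{\ii\lambda\theta}\varphi$. It is strongly continuous on each $\Hs^s$, preserves real fields, fixes constants, and satisfies
\begin{equation}\label{eq:isometry}
|G_\theta f|_s=|f|_s,\qquad|G_\theta f-f|_s\le|\theta|\,|f|_{s+1}\qquad(\theta,s\in\R).
\end{equation}
Set
$$A_\theta=G_{-\theta}(-\Delta)^\g G_\theta,\qquad B_\theta(f,g)=G_{-\theta}B(G_\theta f,G_\theta g).$$
Moving the derivatives onto $\varphi\in\Phi$ gives, uniformly in $\theta$,
\begin{equation}\label{eq:weak}
|\la A_\theta f,\varphi\ra|\lesssim_\varphi|f|_0,\qquad|\la B_\theta(f,g),\varphi\ra|\lesssim_\varphi|f|_0|g|_0.
\end{equation}
We shall also use the following consequence of the H\"older and Sobolev inequalities:
\begin{equation}\label{eq:product}
\|fg\|_{L^2}\lesssim\|f\|_{H^\alpha}\|g\|_{H^{3/2-\alpha}}\qquad(0<\alpha<\tfrac32).
\end{equation}

\begin{proposition}[Energy estimates -- Uniformity along the group]\label{p:energy}
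Let $s\ge0$ and $r>\frac52$. There are $c,C>0$ such that, for all $\theta\in\R$ and all smooth real divergence-free $f,g$,
\begin{align}
\la A_\theta f,f\ra_s&\ge c|f|_{s+\g}^2-C|f|_0^2,\label{eq:E1}\\
|\la B_\theta(g,f),f\ra_s|&\le C|g|_{5/2-\g}|f|_{s+\g}|f|_s&&\text{if $s<\tfrac52-\g$ or $g=f$},\label{eq:E2}\\
|\la B_\theta(f,f),f\ra_s|&\le C|f|_r|f|_s^2,\label{eq:E3}\\
|\la B_\theta(g,f),f\ra_s|&\le C|g|_0|f|_s^2&&\text{if $g$ is constant}.\label{eq:E4}
\end{align}
\end{proposition}

\begin{proof}
By \eqref{eq:isometry} we may take $\theta=0$. Write $S=D^{s/2}$. As $(-\Delta)^\g$ is scalar, its commutator with $S$ has order $s+2\g-1$. Thus
$$\la A_0f,f\ra_s\ge\|(-\Delta)^{\g/2}Sf\|_{L^2}^2-C|f|_{s+\g-1}|f|_{s+\g},$$
and \eqref{eq:E1} follows by interpolation.

Since $g\cdot\nabla$ is skew-symmetric and $S$ commutes with $\p$,
$$\la B(g,f),f\ra_s=\la[S,g\cdot\nabla]f,Sf\ra.$$
It remains to bound the commutator in $L^2$. Define matrices $S_l(\eta)$ by
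$$S(ze^{\ii\eta\cdot x})=\sum_{l\in\Z^3}S_l(\eta)z\,e^{\ii(\eta+l)\cdot x}\qquad(z\in\mathbb C^3,\ \eta\in\Z^3).$$
Commuting an operator with $\partial_j$ preserves its order and multiplies these coefficients by $\ii l_j$. Hence $|S_l(\eta)|\lesssim\la l\ra^{-5}\la\eta\ra^s$. The same argument applies to $e^{-\ii x_j}Se^{\ii x_j}-S$, which has order $s-1$ and coefficients $S_l(\eta+e_j)-S_l(\eta)$. Summing along a shortest lattice path gives
$$|S_l(\eta+\zeta)-S_l(\eta)|\lesssim\la l\ra^{-5}|\zeta|\la\eta\ra^{s-1}\qquad\text{if }|\zeta|\le|\eta|/2.$$
If $|\zeta|>|\eta|/2$, the left-hand side is $\lesssim\la l\ra^{-5}\la\zeta\ra^s$.

The modes $\widehat g(\zeta)$ and $\widehat f(\eta)$ contribute to the Fourier coefficient of $[S,g\cdot\nabla]f$ at $\zeta+\eta+l$ the vector
$$\ii(\widehat g(\zeta)\cdot\eta)\big[S_l(\eta+\zeta)-S_l(\eta)\big]\widehat f(\eta)-\ii(\widehat g(\zeta)\cdot l)S_l(\eta)\widehat f(\eta).$$
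Its length is at most a constant times
$$\la l\ra^{-4}\big(\la\zeta\ra\la\eta\ra^s+\mathbf 1_{s>1}\la\zeta\ra^s\la\eta\ra\big)|\widehat g(\zeta)||\widehat f(\eta)|.$$
Here we used that $\la\zeta\ra^s\la\eta\ra\lesssim\la\zeta\ra\la\eta\ra^s$ when $s\le1$ and $|\zeta|>|\eta|/2$. Let $f^{[s]}$ be the scalar function with Fourier coefficients $\la\eta\ra^s|\widehat f(\eta)|$. Summing over $l$, we get
$$\|[S,g\cdot\nabla]f\|_{L^2}\lesssim\|g^{[1]}f^{[s]}\|_{L^2}+\mathbf 1_{s>1}\|g^{[s]}f^{[1]}\|_{L^2}.$$
This gives \eqref{eq:E4} at once, and \eqref{eq:E3} because $\|f^{[1]}\|_{L^\infty}\lesssim|f|_r$. For \eqref{eq:E2}, apply \eqref{eq:product} to the first product with $\alpha=\frac32-\g$. The second product equals the first if $g=f$. If $1<s<\frac52-\g$, apply \eqref{eq:product} to it with $\alpha=\frac52-\g-s$.
\end{proof}

\subsection{Layered fields and waves}\label{ss:waves}
Let $\Z^3_*=\{(k,n)\in\Z^3:k\ne0\}$. For $\xi=(k,n)\in\Z^3_*$, the plane $\xi^\perp$ has an orthonormal basis formed by the horizontal vector $(k^\perp/|k|,0)$ and
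$$\mathsf p_\xi=|\xi|^{-1}\big(-nk/|k|,\,|k|\big).$$
Consequently, we have the orthogonal decomposition
$$\Ls^2=\Ss\oplus\bigoplus_{k\ne0}\Ws_k,\qquad\Ss=\{f\in\Ls^2:f_3\text{ is constant}\},$$
where $\Ws_k$ is the closed span of the fields $\mathsf p_{k,n}e^{\ii(k,n)\cdot x}$, $n\in\Z$. We call the elements of $\Ss$ \emph{layered}; they satisfy $\nabla_h\cdot f_h=0$. Each summand is invariant under $(-\Delta)^\g$. It is also invariant under $L$, since $\sigma\cdot\nabla$ preserves $\Ss$ and the horizontal wave number, and $L$ is skew-symmetric.

Let $U$ be a periodic primitive of $V$, and let $\Psi$ act on functions, and componentwise on fields, by
$$(\Psi f)(y)=f(y_h+aU(y_3),y_3).$$
This change of variables preserves volume and maps $\Ss$ onto itself. Moreover,
\begin{equation}\label{eq:Psi}
\Psi\nabla_h=\nabla_h\Psi,\qquad\Psi\partial_3=(\partial_3-aV\cdot\nabla_h)\Psi,\qquad\Psi L=\partial_3\Psi\ \text{ on }\Ss.
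\end{equation}
In particular, $|f|_s=\|\Psi f\|_{H^s}$ on $\Ss$. All frequencies in $\Ss$ are integers, and an eigenfunction in $\Ss$ with $k=0$ and $\lambda=0$ is constant.

In the above basis of $\Ws_k$, the operator $-\ii L$ is the matrix
$$J_k(a)=\mathrm{diag}(n)_{n\in\Z}+a(\beta_{n,n'})_{n,n'\in\Z},\qquad\beta_{n,n'}=(k\cdot b_{|n-n'|})\,c_{n,n'}.$$
Here $b_m=0$ for $m=0$ and for $m>20$, and
$$c_{n,n'}=\mathsf p_{k,n}\cdot\mathsf p_{k,n'}=\frac{|k|^2+nn'}{|(k,n)|\,|(k,n')|}$$
is the cosine of the angle between $(k,n)$ and $(k,n')$. The matrix $\beta$ is bounded and symmetric. So $J_k(a)$ is a self-adjoint holomorphic family of type (A) with compact resolvent. By Rellich's theorem \cite[Theorem VII.3.9]{Kato}, its eigenvalues, with multiplicity, are given by real-analytic functions of $a\in\R$.

We label these functions $\lambda_{k,n}(a)$ so that $\lambda_{k,n}(0)=n$. The corresponding orthonormal eigenfunctions $\varphi_\xi$, $\xi\in\Z^3_*$, are called \emph{waves}. From now on, $\Phi$ consists of the waves and of an eigenbasis of $\Ss$. Complex conjugation shows that
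\begin{equation}\label{eq:odd}
\lambda_{-\xi}(a)=-\lambda_\xi(a)
\end{equation}
for small $a$, and hence for all $a$ by analyticity.

\subsection{Absence of resonances}

\begin{theorem}[Non-resonance]\label{t:nonres}
There is a countable set $E\subset\R$ such that, for $a\notin E$, $d\in\{1,2,3\}$ and $\xi_1,\dots,\xi_d\in\Z^3_*$,
$$\lambda_{\xi_1}(a)+\dots+\lambda_{\xi_d}(a)\in\Z\qquad\Longrightarrow\qquad d=2\ \text{ and }\ \xi_2=-\xi_1.$$
\end{theorem}

\begin{proof}
A non-constant real-analytic function takes integer values at only countably many points, and there are countably many tuples. So it suffices to assume that $\sum_j\lambda_{\xi_j}(a)$ is independent of $a$, and to deduce that $d=2$ and $\xi_2=-\xi_1$. Write $\xi_j=(k_j,n_j)$.

\smallskip
\emph{Step 1: The second and third Taylor coefficients.}
Fix $\xi=(k,n)\in\Z^3_*$ and put
$$\kappa=|k|,\qquad\rho=|\xi|^2,\qquad Q_\xi(z)=(\rho+z)^2-4n^2z.$$
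The eigenvalues of $J_k(0)$ are simple and $\beta_{n,n}=0$. The Rayleigh-Schr\"odinger formulas therefore give $\lambda_\xi(a)=n+a^2\lambda^{(2)}_\xi+a^3\lambda^{(3)}_\xi+O(a^4)$, with the finite sums
$$\lambda^{(2)}_\xi=-\sum_{p\ne0}\frac{\beta_{n,n+p}^2}{p},\qquad\lambda^{(3)}_\xi=\sum_{p,q\ne0}\frac{\beta_{n,n+p}\,\beta_{n+p,n+q}\,\beta_{n+q,n}}{pq}.$$
For given $m\ge1$ let $\rho_j=\kappa^2+(n+jm)^2$. Then $\rho_1\rho_{-1}=Q_\xi(m^2)$, $\rho_2\rho_{-2}=Q_\xi(4m^2)$, and
\begin{equation}\label{eq:sine}
1-c_{n+jm,n+j'm}^2=\frac{\kappa^2m^2(j-j')^2}{\rho_j\rho_{j'}}.
\end{equation}
Pairing the terms $p=\pm m$ yields
\begin{equation}\label{eq:second}
\lambda^{(2)}_\xi=-\frac{4n\kappa^2}{\rho}\sum_{m=1}^{20}\frac{m^2(k\cdot b_m)^2}{Q_\xi(m^2)}.
\end{equation}

Each product $c_{n,n'}c_{n',n''}c_{n'',n}$ is rational. Thus $\lambda^{(3)}_\xi$ is a cubic polynomial, with rational coefficients, in the coordinates of $b_1,\dots,b_{20}$. For $1\le m\le10$, consider its part of degree two in $b_m$ and degree one in $b_{2m}$. This part comes from the pairs $\{p,q\}=\{m,2m\}$, $\{m,-m\}$ and $\{-m,-2m\}$, and it equals
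$$(k\cdot b_m)^2(k\cdot b_{2m})\,\frac{C_1-2C_0+C_{-1}}{m^2},$$
where $C_j$ is the product of the three cosines between the indices $n+(j-1)m$, $n+jm$ and $n+(j+1)m$.

The vectors $(k,n')$ lie in one plane. We may therefore combine \eqref{eq:sine} with the identity
$$2\cos\alpha\cos\alpha'\cos(\alpha+\alpha')=2-\sin^2\alpha-\sin^2\alpha'-\sin^2(\alpha+\alpha').$$
It follows that $(C_1-2C_0+C_{-1})/m^2$ equals
$$-\frac{\kappa^2}2\Big[\frac1{\rho_1\rho_2}+\frac1{\rho_{-1}\rho_{-2}}+\frac1\rho\Big(\frac4{\rho_2}+\frac4{\rho_{-2}}-\frac1{\rho_1}-\frac1{\rho_{-1}}\Big)-\frac8{\rho_1\rho_{-1}}\Big].$$
With $z=m^2$, the bracket multiplied by $\rho\,Q_\xi(z)Q_\xi(4z)$ is
\begin{align*}
&2\rho\big[(\rho+z)(\rho+4z)+8n^2z\big]+8(\rho+4z)Q_\xi(z)-(10\rho+2z)Q_\xi(4z)\\
&\qquad=-24z\big[\rho(\kappa^2-5n^2)+4(\kappa^2+2n^2)z\big].
\end{align*}
So the part in question is $12m^2h_\xi(m^2)(k\cdot b_m)^2(k\cdot b_{2m})$, where
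$$h_\xi(z)=\frac{\kappa^2}{\rho}\cdot\frac{\rho(\kappa^2-5n^2)+4(\kappa^2+2n^2)z}{Q_\xi(z)\,Q_\xi(4z)}.$$

\smallskip
\emph{Step 2: For every $b\in\R^2$, the following rational function of $z$ vanishes identically:}
\begin{equation}\label{eq:rational}
\sum_{j=1}^d(k_j\cdot b)^3h_{\xi_j}(z).
\end{equation}
By assumption $\sum_j\lambda^{(3)}_{\xi_j}=0$. By algebraic independence, this is an identity of polynomials in $b_1,\dots,b_{20}$. Take the part computed in Step 1 and substitute $b$ for both $b_m$ and $b_{2m}$. This shows that \eqref{eq:rational} vanishes at the ten points $z=1^2,\dots,10^2$. Over the denominator $\prod_jQ_{\xi_j}(z)Q_{\xi_j}(4z)$, its numerator has degree at most $1+4(d-1)\le9$. The claim follows.

\smallskip
\emph{Step 3: Conclusion.}
The function $h_\xi$ depends only on the pair $(\kappa,|n|)$, which we call the type of $\xi$. The roots of $Q_\xi$ are $(|n|\pm\ii\kappa)^2$. They have modulus $\rho$, and different types have no common root. These roots are poles of $h_\xi$. Indeed, for $n\ne0$ they are not real, whereas the zero of the numerator is real. For $n=0$ the root is $-\kappa^2$, whereas the numerator vanishes at $-\kappa^2/4$. All other poles of $h_\xi$ have modulus $\rho/4$.

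Hence functions $h_\xi$ of different types are linearly independent: in a non-trivial combination, a term with the largest $\rho$ has a pole shared by no other term. By Step 2, if $I$ is the set of indices $j$ of one type that occurs, then
$$\sum_{j\in I}(k_j\cdot b)^3=0\qquad\text{for all }b\in\R^2.$$
The vectors $k_j$, $j\in I$, have the same non-zero length. Taking the Laplacian in $b$ gives $\sum_{j\in I}k_j=0$, which rules out $\#I=1$. It also rules out $\#I=3$, because the sum of cubes would then equal $3\prod_j(k_j\cdot b)$, which is not identically zero.

Therefore $d=2$, $k_2=-k_1$ and $|n_2|=|n_1|$. If $n_2=n_1\ne0$, then \eqref{eq:second} gives $\lambda^{(2)}_{\xi_1}+\lambda^{(2)}_{\xi_2}=2\lambda^{(2)}_{\xi_1}\ne0$, contrary to our assumption. Thus $\xi_2=-\xi_1$.
\end{proof}

\section{Local well-posedness and regularity, uniformly in the noise}\label{s:local}
For a continuous path $X:[0,\infty)\to\R$ and $t_0\ge0$, consider the deterministic problem
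\begin{equation}\label{eq:w}
\partial_tw+\nu A_{X_t}w+B_{X_t}(w,w)=0,\qquad w(t_0)=w_0.
\end{equation}
It is understood in integral form, tested against each $\varphi\in\Phi$. For the rest of the paper we fix the exponents
\begin{equation}\label{eq:exponents}
(r,r')=(6,8)\ \text{ if }\nu>0,\qquad\quad\tfrac52<r<r'=\delta\ \text{ if }\nu=0.
\end{equation}

\begin{theorem}[Local well-posedness -- Arbitrary continuous path]\label{t:local}
For $w_0\in\Hs^\delta$, problem \eqref{eq:w} has a unique maximal solution $w\in\mathcal E([t_0,\tau))$, and its mean is constant. The following hold with constants independent of $X$ and $t_0$.
\begin{enumerate}[{\rm(1)}]
\item\label{it:viscous} Let $\nu>0$. Then $w\in C^1((t_0,\tau);\Hs^s)$ for all $s$, and
\begin{equation}\label{eq:decay}
|w(t)-\overline{w_0}|_0\le e^{-\nu(t-t_0)}|w_0-\overline{w_0}|_0.
\end{equation}
If $\tau<\infty$, then $\int_{t_0}^\tau|w|_{\delta+\g}^2\,\dd t=\infty$. For each compact $\mathcal K\subset\Hs^\delta$ there are $T_0\in(0,1]$ and $(R_s)_{s\geq0}$ such that $\tau>t_0+T_0$ and $|w(t_0+T_0)|_s\le R_s$ whenever $w_0\in\mathcal K$.
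\item\label{it:high} Let $\nu\ge0$ and $w_0\in\Hs^{r'}$. Then $w\in C([t_0,\tau);\Hs^r)$ and
\begin{equation}\label{eq:high}
|w(t)|_{r'}\le|w_0|_{r'}\exp\Big(C\int_{t_0}^t(1+|w|_r)\,\dd t'\Big).
\end{equation}
If $\tau<\infty$, then $|w|_r$ is unbounded on $[t_0,\tau)$.
\end{enumerate}
\end{theorem}

\begin{proposition}[Reduction to the pathwise problem]\label{p:ito}
Let $\mu$ be an intensity and $X_t=\int_0^t\sqrt\mu\,\dd W$. Let $(w,\tau)$ be the maximal solution of \eqref{eq:w} with $t_0=0$ and $w_0=u_0$. Then $u(t)=G_{X_t}w(t)$, $t<\tau$, is the unique maximal solution of \eqref{eq:NS}. If $\nu>0$, it satisfies \eqref{eq:smooth}.
\end{proposition}

\begin{proposition}[Global well-posedness -- Small data]\label{p:small}
Let $\nu>0$ and $R\ge1$. There is $\eta=\eta(R)>0$ with the following property. If $|\overline{w_0}|\le R$ and $|w(t_1)-\overline{w_0}|_\delta\le\eta$ for some $t_1\in(t_0,\tau)$, then
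$$\tau=\infty\qquad\text{and}\qquad\int_{t_1}^\infty|w-\overline{w_0}|_{\delta+\g}^2\,\dd t\le1.$$
\end{proposition}

\subsection{Proof of Theorem \ref{t:local}}
We may take $t_0=0$. Recall that $\delta+\g=\frac52-\g$ when $\nu>0$.

\smallskip
\emph{Step 1: Uniqueness and energy decay.}
Let $\nu>0$. By \eqref{eq:product} and duality, $|B_\theta(f,g)|_{-\g}\lesssim|f|_0|g|_{\delta+\g}$. So solutions belong locally to $L^2(\Hs^\g)\cap H^1(\Hs^{-\g})$, and $L^2$-energy identities are justified. The difference $z$ of two solutions $w,w'$ satisfies
$$\frac{\dd}{\dd t}|z|_0^2+c|z|_\g^2\le C|z|_0^2+C|z|_0|w'|_{\delta+\g}|z|_\g.$$
Young's and Gr\"onwall's inequalities give uniqueness. If $\nu=0$, we have instead $\frac{\dd}{\dd t}|z|_0^2\lesssim|w'|_\delta|z|_0^2$, which gives uniqueness in $L^\infty(\Hs^\delta)$. Testing with constants shows that the mean is conserved. The energy identity and Poincar\'e's inequality give \eqref{eq:decay}.

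\smallskip
\emph{Step 2: Existence for $\nu>0$.}
Let $\pi_N$ be the spectral projection of $D$ associated with $[1,N]$. It has finite rank and is orthogonal for each $\la\cdot,\cdot\ra_s$. The Galerkin system
$$\partial_tw^N+\pi_N\big[\nu A_{X_t}w^N+B_{X_t}(w^N,w^N)\big]=0,\qquad w^N(0)=\pi_Nw_0,$$
has a global solution, since $|w^N|_0$ does not increase. Let $f$ take values in $\pi_N\Ls^2$ and solve the linear equation
\begin{equation}\label{eq:lin}
\partial_tf+\pi_N\big[\nu A_{X_t}f+B_{X_t}(w^N,f)\big]=0.
\end{equation}
Put $I_N(t)=\int_0^t|w^N|_{\delta+\g}^2$. By \eqref{eq:E1} and \eqref{eq:E2}, for $0\leq t'\le t$,
\begin{equation}\label{eq:linest}
|f(t)|_s^2+c\int_{t'}^t|f|_{s+\g}^2\le|f(t')|_s^2\,e^{C(t+I_N(t))}.
\end{equation}
This holds for $0\le s<\delta+\g$, and for all $s\ge0$ if $f=w^N$.

Let $\mathcal K$ be compact and $\varepsilon>0$. Each $w_0\in\mathcal K$ can be written as $f_0+g_0$, with $|g_0|_\delta\le\varepsilon$ and $|f_0|_{\delta+\g/2}\le C_{\mathcal K,\varepsilon}$. Accordingly $w^N=f+g$, where $f,g$ solve \eqref{eq:lin} with data $\pi_Nf_0,\pi_Ng_0$. Suppose that $t\le1$ and $I_N(t)\le1$. Apply \eqref{eq:linest} to $g$ with $s=\delta$, and to $f$ with $s=\delta+\frac\g2$. Since $|f|_{\delta+\g}^2\le|f|_{\delta+\g/2}|f|_{\delta+3\g/2}$, we obtain
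$$I_N(t)^{1/2}\le\|g\|_{L^2(0,t;\Hs^{\delta+\g})}+t^{1/4}\|f\|_{L^4(0,t;\Hs^{\delta+\g})}\le C(\varepsilon+t^{1/4}C_{\mathcal K,\varepsilon}).$$
Choose $\varepsilon$, and then $T_0\le1$, so that the right-hand side is at most $\frac12$ for $t\le T_0$. By continuity, $I_N(T_0)\le1$ for all $N$, $X$ and $w_0\in\mathcal K$.

With this bound in hand, the same splitting for arbitrary $\varepsilon$ shows that the values $w^N(t)$, $t\le T_0$, lie in a compact subset of $\Hs^\delta$. By \eqref{eq:weak}, each coefficient $\la w^N,\varphi\ra$ is Lipschitz in time, uniformly in $N$. Hence a subsequence converges in $C([0,T_0];\Hs^\delta)$, and weakly in $L^2(0,T_0;\Hs^{\delta+\g})$. By \eqref{eq:weak} the limit solves \eqref{eq:w}, and by Step 1 the whole sequence converges.

\smallskip
\emph{Step 3: Proof of \eqref{it:viscous}.}
By \eqref{eq:linest} with $f=w^N$, a bound on $|w^N(t')|_s$ gives a bound on $|w^N(t'')|_{s+\g}$ at some $t''$ in any prescribed subinterval of $(t',T_0]$. This bound then persists up to $T_0$. By iteration, $|w(t)|_s\le C(s,t',\mathcal K)$ for $0<t'\le t\le T_0$ and all $s$.

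Continuing the local solution gives the maximal one. It is smooth in space for $t>0$, and $C^1$ in time by the equation. Suppose that $\tau<\infty$ and $\int_0^\tau|w|_{\delta+\g}^2<\infty$. By \eqref{eq:E1} and \eqref{eq:E2}, $|w|_3$ is bounded near $\tau$. Closed balls of $\Hs^3$ are compact in $\Hs^\delta$, so Step 2 extends $w$ beyond $\tau$. This is a contradiction.

\smallskip
\emph{Step 4: The case $\nu=0$ and proof of \eqref{it:high}.}
By \eqref{eq:E1} and \eqref{eq:E3}, the Galerkin solutions satisfy \eqref{eq:high}. If $\nu=0$, this bounds them in $\Hs^{r'}$ on an interval depending only on $|w_0|_{r'}$. If $\nu>0$, they are bounded in $\Hs^{r'}$ on $[0,T_0]$ by \eqref{eq:linest}. In both cases they converge there in $C(\Hs^r)$ to a solution that satisfies \eqref{eq:high}. Continuation gives \eqref{it:high}.

For $\nu=0$ the construction also works backward in time, so \eqref{eq:high} holds between any two times in either order. Thus $|w|_\delta$ is continuous. Together with weak continuity, this gives $w\in C([0,\tau);\Hs^\delta)$. \qed

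\subsection{Proofs of Propositions \ref{p:ito} and \ref{p:small}}

\begin{proof}[Proof of Proposition \ref{p:ito}]
The Galerkin solution at time $t$ is a continuous function of the datum and of $X|_{[0,t]}$. The maximal solution is obtained by concatenating limits of Galerkin solutions. The first interval is deterministic. The length of each later one can be chosen as a function of the $\Hs^{r'}$-norm at its left endpoint. Hence $\tau$ is a stopping time and $w$ is progressively measurable.

Let $\varphi\in\Phi$ have frequency $\lambda$. Put $z=\la u,\varphi\ra$ and $F=-\la\nu(-\Delta)^\g u+B(u,u),\varphi\ra$. The identity in Definition \ref{d:sol}, tested against $\varphi$, reads
$$\dd z=\big(F-\tfrac12\mu\lambda^2z\big)\dd t+\ii\lambda z\,\dd X.$$
By It\^o's formula this is equivalent to $\dd(e^{-\ii\lambda X}z)=e^{-\ii\lambda X}F\,\dd t$, which is \eqref{eq:w} for $G_{-X}u$ tested against $\varphi$. Since $G_{\pm X}$ preserves $\mathcal E$, existence and maximality follow from Theorem \ref{t:local}. Finally, \eqref{eq:smooth} follows from Theorem \ref{t:local}\eqref{it:viscous}, \eqref{eq:isometry} and the H\"older continuity of $X$.
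\end{proof}

\begin{proof}[Proof of Proposition \ref{p:small}]
The field $f=w-\overline{w_0}$ solves
$$\partial_tf+\nu A_{X_t}f+B_{X_t}(f,f)+B_{X_t}(\overline{w_0},f)=0.$$
By \eqref{eq:E1}, \eqref{eq:E2}, \eqref{eq:E4} and interpolation, for each $s\ge0$,
\begin{equation}\label{eq:f}
\frac{\dd}{\dd t}|f|_s^2+c|f|_{s+\g}^2\le C|f|_{\delta+\g}^2|f|_s^2+C_R|f|_0^2\qquad\text{on }(t_0,\tau).
\end{equation}
Take $s=\delta$. By \eqref{eq:decay}, $|f(t)|_0\le\eta e^{-\nu(t-t_1)}$ for $t\ge t_1$. Hence, as long as $C|f|_\delta^2\le c/2$ on $[t_1,t]$,
$$|f(t)|_\delta^2+\frac c2\int_{t_1}^t|f|_{\delta+\g}^2\le\Big(1+\frac{C_R}{2\nu}\Big)\eta^2.$$
For small $\eta$, continuity shows that this holds on $[t_1,\tau)$, and that the integral is at most $1$. Theorem \ref{t:local}\eqref{it:viscous} gives $\tau=\infty$.
\end{proof}

\section{Global bounds for the averaged system}\label{s:limit}
For $f,g\in\Ls^2$ and $\varphi\in\Phi$, define
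$$\la B_\av(f,g),\varphi\ra=\lim_{\Theta\to\infty}\frac1\Theta\int_0^\Theta\la B_\theta(f,g),\varphi\ra\,\dd\theta,$$
and define $\la A_\av f,\varphi\ra$ in the same way. If $\varphi,\varphi',\varphi''\in\Phi$ have frequencies $\lambda,\lambda',\lambda''$, then
\begin{equation}\label{eq:phases}
\begin{aligned}
\la A_\theta\varphi,\varphi''\ra&=e^{\ii\theta(\lambda-\lambda'')}\la(-\Delta)^\g\varphi,\varphi''\ra,\\
\la B_\theta(\varphi,\varphi'),\varphi''\ra&=e^{\ii\theta(\lambda+\lambda'-\lambda'')}\la B(\varphi,\varphi'),\varphi''\ra.
\end{aligned}
\end{equation}
So the limits exist for basis elements, and they retain the terms with zero phase. By \eqref{eq:weak} and density, they exist for all $f,g$ and obey the bounds \eqref{eq:weak}. The \emph{averaged system} is
\begin{equation}\label{eq:av}
\partial_tw_\av+\nu A_\av w_\av+B_\av(w_\av,w_\av)=0,
\end{equation}
again tested against $\Phi$. Recall the exponents $r<r'$ from \eqref{eq:exponents}.

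\begin{theorem}[A priori bounds -- Averaged system]\label{t:av}
For $R\ge1$ and $T<\infty$ there is $K_0\ge R$ with the following property. Let $T'\le T$, and let $w_\av\in C([0,T'];\Hs^r)\cap L^\infty(0,T';\Hs^{r'})$ solve \eqref{eq:av} with $|w_\av(0)|_{r'}\le R$. Then
$$\sup_{t\le T'}|w_\av(t)|_r\le K_0.$$
If $\nu>0$, then $K_0$ does not depend on $T$.
\end{theorem}

We first identify the system. Let $\Pi$ be the orthogonal projection of $L^2$ onto $\Ss$, which is a Fourier multiplier. Put $\mathsf T_\theta f(y)=f(y_h,y_3+\theta)$ and
$$M=\frac1{2\pi}\int_0^{2\pi}\mathsf T_{-\theta}\Psi(-\Delta)^\g\Psi^{-1}\mathsf T_\theta\,\dd\theta.$$
The operator $M$ commutes with all translations. So it is the scalar Fourier multiplier with symbol $M(\xi)=\|(-\Delta)^{\g/2}\Psi^{-1}e^{\ii\xi\cdot y}\|_{L^2}^2$. The maps $\Psi^{\pm1}$ preserve means and $L^2$-norms, and are bounded on $H^\g$. Therefore
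\begin{equation}\label{eq:M}
M(\xi)\eqsim|\xi|^{2\g},\qquad M(\xi)\ge1\ \text{ for }\xi\ne0.
\end{equation}

\begin{lemma}[Decoupling]\label{l:decouple}
Let $w_\av$ be as in Theorem \ref{t:av}. For every $\xi\in\Z^3_*$, the function $|\la w_\av,\varphi_\xi\ra|$ is non-increasing. The layered field $v=\Psi\Pi w_\av$ solves
\begin{equation}\label{eq:v}
\partial_tv+\Pi[(v\cdot\nabla)v]+\nu Mv=0.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $\la B_\av(\varphi,\varphi'),\varphi''\ra\ne0$ for three basis elements. In the notation of \eqref{eq:basis},
$$\lambda+\lambda'-\lambda''=0,\qquad k+k'-k''=0.$$
Moreover, neither $\varphi'$ nor $\varphi''$ is constant, since $(\varphi\cdot\nabla)\varphi'$ vanishes in the first case and always has mean zero.

Assume that at least one of the three elements is a wave. Layered elements have integer frequencies. By \eqref{eq:odd} and Theorem \ref{t:nonres}, exactly two of the elements are waves, and their contributions cancel in both relations. The third element then has $k=0$ and $\lambda=0$, so it is constant. Hence $\varphi$ is constant and $\varphi'=\varphi''$.

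Theorem \ref{t:nonres} also shows that the frequency of a wave differs from that of every other basis element. Thus $z=\la w_\av,\varphi_\xi\ra$ solves
$$\dot z+\Big(\nu\|(-\Delta)^{\g/2}\varphi_\xi\|_{L^2}^2+\la(\overline{w_\av}\cdot\nabla)\varphi_\xi,\varphi_\xi\ra\Big)z=0.$$
The second coefficient is purely imaginary, so $|z|$ does not increase.

The same analysis shows that $\Pi w_\av$ solves \eqref{eq:av} by itself. By \eqref{eq:Psi}, $\Psi G_\theta=\mathsf T_\theta\Psi$ on $\Ss$. Hence $A_\av$ is conjugate to $M$ on $\Ss$, and for layered $v,\phi$,
$$\la B_\theta(\Psi^{-1}v,\Psi^{-1}v),\Psi^{-1}\phi\ra=\big\la(v\cdot\nabla)v-av_3\,(V(y_3-\theta)\cdot\nabla_h)v,\,\phi\big\ra.$$
Since $V$ has mean zero, averaging in $\theta$ gives \eqref{eq:v}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:av}]
The norm $|\cdot|_r$ is diagonal in the basis $\Phi$. By Lemma \ref{l:decouple}, it is therefore enough to bound $\|v\|_{H^r}$. Below, constants depend on $R$, and also on $T$ if $\nu=0$.

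The component $v_3$ is constant in space and time, and $\nabla_h\cdot v_h=0$. Let $\zeta=\partial_1v_2-\partial_2v_1$, and let $v^\flat(t,y_3)$ be the horizontal average of $v_h$. Then $v_h=v^\flat+\nabla_h^\perp\Delta_h^{-1}\zeta$. With $\mathcal D=\partial_t+v\cdot\nabla+\nu M$, equation \eqref{eq:v} gives
\begin{equation}\label{eq:vort}
\mathcal D\zeta=0,\qquad\mathcal D\partial_j\zeta=-\partial_jv_h\cdot\nabla_h\zeta\ \ (j=1,2,3),\qquad(\partial_t+v_3\partial_3+\nu M)v^\flat=0.
\end{equation}

\smallskip
\emph{Step 1: The case $\nu>0$, $\g\ge1$.}
Testing the first equation with $\zeta$ and using \eqref{eq:M} gives $\int_0^{T'}\|\nabla\zeta\|_{L^2}^2\le C$. Since $v_3$ is constant, the $H^1$-estimate for \eqref{eq:v} reads
$$\frac{\dd}{\dd t}\|\nabla v\|_{L^2}^2+c\|\nabla v\|_{H^1}^2\le C\|\nabla_hv\|_{L^3}\|\nabla v\|_{L^2}\|\nabla v\|_{L^6}.$$
Here $\|\nabla_hv\|_{L^3}\lesssim\|\nabla\zeta\|_{L^2}$. Hence $f=v-\overline v$ satisfies $\int_0^{T'}\|f\|_{H^2}^2\le C$.

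Now use \eqref{eq:E2} with $a=0$, in which case $D=1-\Delta$. As $\frac52-\g\le2$, we obtain
$$\frac{\dd}{\dd t}\|f\|_{H^r}^2\le C\|f\|_{H^2}^2\|f\|_{H^r}^2.$$
Gr\"onwall's inequality completes this case.

\smallskip
\emph{Step 2: A transport estimate when $\nu=0$ or $\g<1$.}
Let $Z=L^\infty_{y_3}L^p_{y_h}$. If $\nu>0$ take $p=\infty$. If $\nu=0$ take $p>2$ with $H^{\delta-5/2}(\T^2)\subset L^p(\T^2)$. In both cases $H^{r'-2}(\T^3)\subset Z$, by the Sobolev and trace theorems. So $\nabla\zeta\in L^\infty(0,T';Z)$.

We claim that there is $\alpha\in[0,\nu]$, positive if $\nu>0$, such that
\begin{equation}\label{eq:max}
e^{\alpha t}\|g(t)\|\le\|g(0)\|+\int_0^te^{\alpha t'}\|\mathcal Dg(t')\|\,\dd t'.
\end{equation}
Here either $g=\zeta$ and the norm is that of $L^\infty$, or $g=\partial_j\zeta$ and the norm is that of $Z$.

If $\nu=0$, then $v$ is Lipschitz in space. Its flow maps horizontal tori onto horizontal tori and preserves their area. Integration along the flow gives \eqref{eq:max} with $\alpha=0$.

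If $\nu>0$ and $\g<1$, we use a maximum principle, as in \cite{CC}. One has
$$(-\Delta)^\g g(x)=\mathrm{p.v.}\int_{\T^3}(g(x)-g(x'))\,\mathsf K(x-x')\,\dd x',$$
where $\mathsf K$ is a positive multiple of the periodization of $|x|^{-3-2\g}$; see \cite{RS}. In particular, $\mathsf K\ge c_\g$ for some $c_\g\in(0,1]$. So $(-\Delta)^\g g\ge c_\g g$ at each maximum point of a mean-zero function $g\in C^2$. This property is preserved under conjugation by volume-preserving diffeomorphisms and under averaging. Hence $M$ has it too.

Since $r'=8$, the functions $\zeta$ and $\partial_j\zeta$ are $C^1$ in time and $C^2$ in space, and they have mean zero. Evaluating $\mathcal Dg$ at maximum points of $\pm g$ gives \eqref{eq:max} with $\alpha=\nu c_\g$.

\smallskip
\emph{Step 3: Conclusion when $\nu=0$ or $\g<1$.}
By \eqref{eq:max}, $\|\zeta(t)\|_{L^\infty}\le Ce^{-\alpha t}$. We use a logarithmic inequality of the type in \cite{BKM}. If $g$ has mean zero on $\T^2$ and $\|g\|_{L^\infty}\le\Lambda$, then
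$$\|\nabla_h\nabla_h^\perp\Delta_h^{-1}g\|_{L^\infty}\lesssim\Lambda\log\big(e+\|\nabla_hg\|_{L^p}/\Lambda\big).$$
Indeed, the $j$-th dyadic block on the left is $\lesssim\min\{\Lambda,2^{-j(1-2/p)}\|\nabla_hg\|_{L^p}\}$.

Put $Y_h=e^{\alpha t}\|\nabla_h\zeta\|_Z$ and $Y_3=e^{\alpha t}\|\partial_3\zeta\|_Z$. Applying the inequality on each layer gives $\|\nabla_hv\|_{L^\infty}\le Ce^{-\alpha t}\log(e+Y_h)$. By \eqref{eq:vort} and \eqref{eq:max},
$$Y_h(t)\le C+C\int_0^te^{-\alpha t'}Y_h\log(e+Y_h)\,\dd t'.$$
It follows that $Y_h\le C$.

The last equation in \eqref{eq:vort} is diagonal in Fourier space. With \eqref{eq:M}, it gives $\|\partial_3v^\flat\|_{L^\infty}\le Ce^{-\alpha t}$. Since $\nabla_h^\perp\Delta_h^{-1}$ maps $L^p(\T^2)$ to $L^\infty(\T^2)$, we get $\|\partial_3v\|_{L^\infty}\le Ce^{-\alpha t}(1+Y_3)$. Therefore
$$Y_3(t)\le C+C\int_0^te^{-\alpha t'}(1+Y_3)Y_h\,\dd t',$$
and $Y_3\le C$. Altogether, $\|\nabla v(t)\|_{L^\infty}\le Ce^{-\alpha t}$.

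Finally, $\Pi$ and $M\ge0$ commute with the Littlewood-Paley blocks $\Delta_j$ on $\T^3$. Estimate each $\Delta_jv$ in $L^2$, and use the commutator bound \cite[Lemma 2.100]{BCD}
$$\big\|\big(2^{jr}\|[\Delta_j,v\cdot\nabla]v\|_{L^2}\big)_j\big\|_{\ell^2}\lesssim\|\nabla v\|_{L^\infty}\|v\|_{H^r}.$$
This gives $\|v(t)\|_{H^r}\lesssim\|v(0)\|_{H^r}\exp\big(C\int_0^t\|\nabla v\|_{L^\infty}\big)\le C$.
\end{proof}

\section{Global smooth solutions via averaging}\label{s:proof}
Let $\Gamma=\{\varpi_1,\varpi_2,\dots\}$ enumerate the non-zero numbers of the form $\lambda+\lambda'-\lambda''$, where $\lambda,\lambda',\lambda''$ are frequencies of elements of $\Phi$. Since $0$ is a frequency, $\Gamma$ contains every non-zero phase in \eqref{eq:phases}. For an integer $\ell\ge1$, we say that a continuous path $X$ is \emph{$\ell$-oscillating on} $J=[t_0,t_1]$ if
$$\Big|\int_{t_0}^te^{\ii\varpi_jX_{t'}}\,\dd t'\Big|\le\frac1\ell\qquad\text{for all }t\in J\text{ and }j\le\ell.$$
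The main results follow from the next two statements, the first of which is deterministic.

\begin{theorem}[Averaging -- No blow-up along oscillating paths]\label{t:averaging}
Let $R\ge1$ and $J=[t_0,t_1]$. Let $K_0$ be given by Theorem \ref{t:av} with $T=t_1-t_0$. There is $\ell$ such that, if $X$ is $\ell$-oscillating on $J$ and $|w_0|_{r'}\le R$, then the solution of \eqref{eq:w} satisfies
$$\tau>t_1\qquad\text{and}\qquad\sup_{t\in J}|w(t)|_r\le K_0+1.$$
\end{theorem}

\begin{lemma}[Oscillation of Brownian paths]\label{l:BM}
Let $\varpi\ne0$, $T,\varepsilon>0$ and $\mu\ge8/(\varpi^2\varepsilon)$. Then
\begin{equation}\label{eq:BM}
\P\Big(\sup_{t\le T}\Big|\int_0^te^{\ii\varpi\sqrt\mu W_{t'}}\dd t'\Big|\ge\varepsilon\Big)\le4\exp\Big(-\frac{\varpi^2\varepsilon^2\mu}{64T}\Big).
\end{equation}
For fixed $J$ and $\ell$, the events
\begin{equation}\label{eq:event}
\Omega_\mu=\{\sqrt\mu\,W\text{ is $\ell$-oscillating on }J\}
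\end{equation}
satisfy \eqref{eq:prob}, and almost every $\omega$ lies in $\Omega_\mu$ for all sufficiently large $\mu$.
\end{lemma}

Both are proved in Subsection \ref{ss:averaging}.

\subsection{Proofs of the main results}\label{ss:proofs}
By Proposition \ref{p:ito} and \eqref{eq:isometry}, it suffices to estimate $w=G_{-X}u$.

\begin{proof}[Proof of Theorem \ref{t:main}]
Take $T_0$ and $(R_s)$ from Theorem \ref{t:local}\eqref{it:viscous}. Let $R\ge\max\{1,R_8\}$ also bound $|u_0|_0$ on $\mathcal K$. Let $K_0$ and $\eta$ be given by Theorem \ref{t:av} and Proposition \ref{p:small}. Since $K_0$ does not depend on the length of the time interval, we can choose $T_1>T_0$ with
$$(K_0+1)^{\delta/6}(Re^{-\nu T_1})^{1-\delta/6}\le\eta.$$
Let $\ell$ be given by Theorem \ref{t:averaging} for $J=[T_0,T_1]$, and define $\Omega_\mu$ by \eqref{eq:event}. Lemma \ref{l:BM} gives both probabilistic assertions.

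Fix $\omega\in\Omega_\mu$ and $u_0\in\mathcal K$, and put $f=w-\overline{u_0}$. As $|w(T_0)|_8\le R$, Theorem \ref{t:averaging} gives $\tau>T_1$ and $|f|_6\le|w|_6\le K_0+1$ on $J$. Interpolating with \eqref{eq:decay}, we find $|f(T_1)|_\delta\le\eta$. By Proposition \ref{p:small},
$$\tau=\infty\qquad\text{and}\qquad\int_{T_0}^\infty|f|_{\delta+\g}^2\,\dd t\le T_1(K_0+1)^2+1.$$
Now \eqref{eq:f}, \eqref{eq:decay} and $|f(T_0)|_{2s}\le R_{2s}$ bound $\sup_{t\ge T_0}|f(t)|_{2s}$ by a constant depending only on $s$ and $\mathcal K$. The stated decay follows from $|f|_s^2\le|f|_{2s}|f|_0$ and $T_0\le1$. The regularity \eqref{eq:smooth} is part of Proposition \ref{p:ito}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:euler}]
Apply Theorem \ref{t:averaging} and Lemma \ref{l:BM} with $J=[0,T]$. The bound in $H^\delta$ follows from \eqref{eq:high}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:as}]
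\emph{Step 1: Let $J=[t_0,t_1]$, $\ell$ and $\varepsilon'\in(0,1)$ be given. There is an adapted intensity on $J$, with a.s.\ finitely many jumps, for which $X$ is a.s.\ $\ell$-oscillating on $J$. With probability at least $1-\varepsilon'$, it equals a deterministic constant $\mu_1$.}

Set $\varrho_0=t_0$. If $\varrho_{m-1}<t_1$, use a constant intensity $\mu_m$ starting at $\varrho_{m-1}$. Keep it until the first time $\varrho_m$ at which either $t=t_1$ or
$$\max_{j\le\ell}\Big|\int_{\varrho_{m-1}}^te^{\ii\varpi_jX_{t'}}\dd t'\Big|=\frac{2^{-m}}\ell.$$
By the strong Markov property and \eqref{eq:BM}, we can choose deterministic $\mu_m$ so large that $\P(\varrho_m<t_1\,|\,\mathscr F_{\varrho_{m-1}})\le\varepsilon'$. Then at least $m$ switches occur with probability at most $(\varepsilon')^m$. So the procedure a.s.\ reaches $t_1$. Summing over $m$ shows that $X$ is $\ell$-oscillating on $J$.

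\smallskip
\emph{Step 2: Conclusion.}
If $\nu>0$, apply Step 1 with $\varepsilon'=\varepsilon/2$ and with $J,\ell$ from the proof of Theorem \ref{t:main}. Use the intensity $\mu_1$ outside $J$. That proof used only that $X$ is continuous and $\ell$-oscillating on $J$, so (1) follows.

If $\nu=0$, let $N_0\ge1$ bound $|\cdot|_\delta$ on $\mathcal K$. Given $N_m$, Theorem \ref{t:averaging} and \eqref{eq:high} provide $\ell_m$ and $N_{m+1}$ with the following property. If $|w(m)|_\delta\le N_m$ and $X$ is $\ell_m$-oscillating on $[m,m+1]$, then $\tau>m+1$ and $|w(m+1)|_\delta\le N_{m+1}$. Applying Step 1 on each $[m,m+1]$ with $\varepsilon'=2^{-m-2}\varepsilon$ gives (1).

In both cases, with probability at least $1-\varepsilon/2$, no switch occurs in any application of Step 1. On this event $X$ coincides with the path generated by a deterministic piecewise constant intensity. This proves (2).
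\end{proof}

\begin{remark}
The path $X_t=\beta t$ is $\ell$-oscillating on $J$ for large $|\beta|$. So the existence statements and the bounds in Theorems \ref{t:main} and \ref{t:euler} also hold when the noise is replaced by the steady term $\beta\,\p[(\sigma\cdot\nabla)u]$ with $|\beta|$ large. Compare \cite{FHLN}, where a deterministic vector field transports the vorticity.
\end{remark}

\subsection{Averaging -- Proofs of Theorem \ref{t:averaging} and Lemma \ref{l:BM}}\label{ss:averaging}

\begin{proof}[Proof of Theorem \ref{t:averaging}]
Suppose that the claim fails for each $\ell$, with a path $X^\ell$ and a solution $w^\ell$. By Theorem \ref{t:local}\eqref{it:high}, there is a first time $t^\ell\in J$ at which $|w^\ell|_r=K_0+1$. Redefine $w^\ell(t)=w^\ell(t^\ell)$ for $t\ge t^\ell$.

By \eqref{eq:high}, the functions $w^\ell$ are bounded in $\Hs^{r'}$, uniformly on $J$. By \eqref{eq:weak}, each coefficient $\la w^\ell,\varphi\ra$ is Lipschitz, uniformly in $\ell$. Along a subsequence, therefore, $t^\ell\to t_*$ and $w^\ell\to w_\av$ in $C(J;\Hs^r)$. The limit satisfies
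$$w_\av\in L^\infty(J;\Hs^{r'}),\qquad|w_\av(t_0)|_{r'}\le R,\qquad|w_\av(t_*)|_r=K_0+1.$$
This contradicts Theorem \ref{t:av}, once we show that $w_\av$ solves the autonomous system \eqref{eq:av} on $[t_0,t_*]$.

For $\varpi\in\Gamma$ and $h\in L^1(J)$ we have
\begin{equation}\label{eq:RL}
\lim_{\ell\to\infty}\int_Je^{\ii\varpi X^\ell_t}h(t)\,\dd t=0.
\end{equation}
For indicators of intervals this follows from the definition of $\ell$-oscillation, and the general case follows by density.

Fix $\varphi\in\Phi$ and $t<t_*$, and put $z=\pi_Nw_\av$. By \eqref{eq:weak}, uniformly on $J$,
$$\big|\la B_{X^\ell}(w^\ell,w^\ell)-B_{X^\ell}(z,z),\varphi\ra\big|\lesssim_{\varphi,K_0}\sup_J|w^\ell-z|_0.$$
The field $z$ is a finite combination of basis elements with continuous coefficients. Hence \eqref{eq:phases} and \eqref{eq:RL} give
$$\lim_{\ell\to\infty}\int_{t_0}^t\la B_{X^\ell}(z,z),\varphi\ra\,\dd t'=\int_{t_0}^t\la B_\av(z,z),\varphi\ra\,\dd t'.$$
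As $N\to\infty$, we have $z\to w_\av$ in $C(J;\Ls^2)$. It follows that
$$\lim_{\ell\to\infty}\int_{t_0}^t\la B_{X^\ell}(w^\ell,w^\ell),\varphi\ra\,\dd t'=\int_{t_0}^t\la B_\av(w_\av,w_\av),\varphi\ra\,\dd t'.$$
The same argument applies to the linear term. For large $\ell$, $w^\ell$ solves \eqref{eq:w} on $[t_0,t]$. Passing to the limit gives \eqref{eq:av}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:BM}]
Let $q=\varpi\sqrt\mu$ and $\mathcal M_t=\int_0^te^{\ii qW}\dd W$. By It\^o's formula,
$$\int_0^te^{\ii qW_{t'}}\dd t'=\frac2{q^2}\big(1-e^{\ii qW_t}\big)+\frac{2\ii}q\mathcal M_t.$$
The first term has modulus at most $\varepsilon/2$. So the event in \eqref{eq:BM} forces $\sup_{t\le T}|\mathcal M_t|\ge|q|\varepsilon/4$. The real and imaginary parts of $\mathcal M$ have quadratic variation at most $T$ on $[0,T]$. By the exponential martingale inequality, each reaches the level $x$ in modulus with probability at most $2e^{-x^2/(2T)}$. The choice $x=|q|\varepsilon/(4\sqrt2)$ gives \eqref{eq:BM}.

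Apply \eqref{eq:BM} to $W_{t_0+\cdot}-W_{t_0}$, with $\varepsilon=1/\ell$ and $\varpi=\varpi_1,\dots,\varpi_\ell$. This gives \eqref{eq:prob} for large $\mu$, and hence for all $\mu$ after enlarging $C$.

Almost surely, the occupation measure of $W$ on each interval $[t_0,t]$ has an integrable density, given by the local time. By the Riemann-Lebesgue lemma, $\int_{t_0}^te^{\ii qW}\dd t'\to0$ as $|q|\to\infty$. These integrals are $1$-Lipschitz in $t$, so the convergence is uniform on $J$. The last assertion follows.
\end{proof}

\subsection{On the exponential rate}
For $u_0\in\Hs^{r'}$ and $T,K<\infty$, consider the event
$$\mathcal G_\mu=\Big\{\tau>T,\ \sup_{t\le T}|u(t)|_{r'}\le K\Big\}.$$
By Theorem \ref{t:averaging}, \eqref{eq:high} and Lemma \ref{l:BM}, $\P(\Omega\setminus\mathcal G_\mu)\le Ce^{-c\mu}$ if $K$ is large enough. This rate is optimal for any datum whose deterministic solution blows up by time $T$. For $\nu=0$, such data are the subject of \cite{ABC}.

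\begin{proposition}[Optimality of the rate]\label{p:sharp}
Let $\nu\ge0$ and $u_0\in\Hs^{r'}$. Suppose that the solution without noise blows up at or before time $T$. Then for each $K$ there is $C'$ such that $\P(\Omega\setminus\mathcal G_\mu)\ge\frac12e^{-C'\mu}$ for all $\mu>0$.
\end{proposition}

\begin{proof}
Suppose that there are paths $X^j\to0$, uniformly on $[0,T]$, whose solutions from $u_0$ exist on $[0,T]$ and satisfy $|w^j|_{r'}\le K$. As above, a subsequence converges in $C([0,T];\Hs^r)$. By the strong continuity of $G$, the limit solves \eqref{eq:w} with $X=0$. This contradicts uniqueness and Theorem \ref{t:local}\eqref{it:high}.

Hence there is $x>0$, independent of $\mu$, such that $\mathcal G_\mu$ fails whenever $\sup_{t\le T}|\sqrt\mu\,W_t|\le x$. By the classical small ball estimate for Brownian motion, this has probability at least $\frac12\exp(-\pi^2T\mu/(8x^2))$.
\end{proof}

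\end{document}
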